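\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\medskip\noindent\textbf{Remark}.}{\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\qq}{\mathfrak{Q}}
\newcommand{\ra}{\rightarrow}
\newcommand{\st}{^\times}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
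\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Reg}{\mathrm{Reg}}

\begin{document}

\title[Rubin--Stark for multiquadratic extensions]{The Rubin--Stark Conjecture at infinite places for multiquadratic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The conjectures built on Tate sequences predict congruences between leading terms of $L$-functions. Over a general number field there are no special units or $p$-adic $L$-functions with which to prove them. We prove the Rubin--Stark Conjecture, at the infinite places, for every multiquadratic extension of every totally imaginary number field, provided that $S$ contains the primes above $2$. The same holds over an arbitrary number field under a condition on signatures. The congruence is obtained from the equivariant index theorem on an arithmetic quotient of a product of hyperbolic $3$-spaces. As a consequence, we obtain cases of the Equivariant Tamagawa Number Conjecture over base fields of any signature.
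\end{abstract}

\maketitle

\section{Introduction} \label{intro}

In \cite[Ch.~II]{tate}, Tate uses the cohomology of $S$-units to determine the leading term at $s=0$ of the $L$-function of a rational character. The conjectures that have since been formulated in terms of Tate sequences assert more, namely that the leading terms for different characters of a Galois extension $L/K$ of number fields satisfy congruences. These are Chinburg's root number conjecture \cite{chinburg}, the Lifted Root Number Conjecture \cite{grw} and the Equivariant Tamagawa Number Conjecture (ETNC). When $G=\Gal(L/K)$ is abelian, the most concrete prediction of this kind is the Rubin--Stark Conjecture \cite{rubin}, which follows from the ETNC by \cite{burns:cong}. Its algebraic side is governed by the Tate sequence for small $S$ of Ritter and Weiss \cite{rw}, whose connecting homomorphisms are studied by Buckingham in \cite{buck:conn}.

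The main known cases of the Rubin--Stark Conjecture depend on a special base field: $\Q$, an imaginary quadratic field, or a totally real field with $L$ a CM field \cite{dk}. A list may be found in \cite[Section 2]{bmc}. Over a general base, the natural test is a \emph{multiquadratic} extension, one for which $G$ has exponent $2$. Here Stark's Conjecture over $\Q$ is known, and what remains is a congruence modulo $|G|$ among the class numbers and units of the quadratic subextensions.

Rubin \cite[Theorem 3.5]{rubin} settled the case $|G|=2$. Larger groups were considered by Dummit--Sands--Tangedal \cite{dst} in rank one, by Sands \cite{sands} for Popescu's weaker conjecture, and by Macias Castillo \cite{mc} and Bullach--Macias Castillo \cite{bmc}. For certain biquadratic extensions, Buckingham \cite{buck:rubin} showed that Rubin's conjecture is equivalent to the ETNC. Apart from small groups and special base fields, the known results require $S$ to be large compared with the rank of $G$. They do not reach the largest multiquadratic extension of a totally imaginary field unramified outside $S$. For that extension, the evident divisibility of the individual terms of the congruence falls short by a factor $2^{r_2+1}$, where $r_2$ is the number of complex places of $K$.

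Our aim is to supply this factor. We prove in Theorem \ref{main} that \emph{the Rubin--Stark Conjecture holds for every multiquadratic extension $L/K$, with respect to a set $V$ of split infinite places, whenever $S$ contains the primes above $2$ and the elements of $K\st$ of even valuation outside $S$ take all signatures at the real places in $V$.} The last condition is empty when $L$ is totally imaginary. In general, both conditions hold as soon as $S$ contains a finite set depending only on $K$. No restriction is placed on $G$, on the ramification or on class groups. We do not treat the cases in which $V$ contains a finite place or $S$ omits a prime above $2$, so the conjecture for multiquadratic extensions is not proved in its entirety.

The proof is topological. Each quadratic extension of $K$ that occurs in the congruence gives involutions in one $S$-arithmetic quaternion group. Their fixed points on a product of hyperbolic $3$-spaces form tori, and the number of tori is a relative class number. We construct a class in the $2$-adic $K$-theory of the group whose restrictions to these tori are the determinants in Rubin's conjecture. The congruence then says that the index of the Dirac operator twisted by this class is a $2$-adic integer. Each complex place contributes the denominator $2$ that the fixed point formula attaches to a half-turn.

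The use of torsion in arithmetic groups to bound denominators of zeta values of totally real fields is due to Serre and Brown; see \cite{brown}. The divisibility of fixed point counts for involutions goes back to Conner--Floyd and Atiyah--Bott \cite{ab}. Obtaining odd $K$-theory classes from Galois symmetry is an idea of \'etale $K$-theory \cite{df}. The additional ingredient here is to work modulo the class of the standard representation. This allows every element of the absolute Galois group to be used, and so reaches the whole of Rubin's lattice.

We fix notation in Section \ref{notation} and make the conjecture explicit in Section \ref{element}. The manifold and the class are constructed in Sections \ref{manifold} and \ref{class}. The theorem is proved in Section \ref{congruence}, and Section \ref{cors} contains applications to Stark's rank one conjecture and to the ETNC.

\section{Notation, assumptions and conventions} \label{notation}

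Number fields lie in a fixed algebraic closure $\Qb$, in which we choose a square root $i$ of $-1$. We write $G_K=\Gal(\Qb/K)$, and $\kappa:G_K\ra\Z_2\st$ is the cyclotomic character. For $a\in K\st$, $\chi_a$ is the character $g\mapsto g(\sqrt a)/\sqrt a$. Absolute values are normalized so that the product formula holds.

Throughout, $L/K$ is multiquadratic with Galois group $G$, and $S$ is a finite set of places of $K$ containing the infinite and ramified ones. The $S$-class-group is $\Cl_S(K)$, and $d$ is its $2$-rank. We let $K(S,2)$ be the subgroup of $K\st/K^{\times2}$ of elements with even valuation outside $S$. It has order $2^{|S|+d}$.

\subsection{The conjecture} \label{conjecture}

Let $T$ be a finite set of primes outside $S$ such that $\oh_{L,S,T}\st$ is torsion-free, this being the group of $S$-units of $L$ congruent to $1$ modulo all primes above $T$. Let $V=\{v_1,\dots,v_r\}$ be a proper subset of $S$ consisting of places that split completely in $L$. Put
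\[ R=S\smallsetminus V,\qquad n=|R|. \]
Choose $v_0\in R$, and a place $w_j$ of $L$ above each $v_j$. For a character $\chi$ of $G$ with idempotent $e_\chi$, set
\[ \delta_T(\chi)=\prod_{\q\in T}(1-\chi(\q)\Nm\q),\qquad
\theta=\sum_\chi \delta_T(\chi)\lim_{s\ra0}s^{-r}L_S(s,\chi)\,e_\chi . \]
The \emph{Rubin--Stark element} $\epsilon_T\in\R\otimes\bigwedge^r_{\Z[G]}\oh_{L,S,T}\st$ is the element that the Dirichlet map $u\mapsto-\sum_w\log|u|_w\,w$ sends to
\[ \theta\cdot(w_1-w_0)\wedge\dots\wedge(w_r-w_0). \]
A homomorphism $\varphi:\oh_{L,S,T}\st\ra\Z$ determines the $G$-homomorphism $\varphi^G(u)=\sum_{\sigma\in G}\varphi(\sigma^{-1}u)\sigma$, and all $G$-homomorphisms to $\Z[G]$ arise in this way. Put
\[ \Theta_T(\varphi_1,\dots,\varphi_r)=(\varphi_1^G\wedge\dots\wedge\varphi_r^G)(\epsilon_T). \]
The \emph{Rubin--Stark Conjecture} \cite[Conjecture B$'$]{rubin} asserts that this element lies in $\Z[G]$ for all $\varphi_1,\dots,\varphi_r$. Its validity does not depend on the choices of $v_0$ and the $w_j$.

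\subsection{Key assumptions} \label{assumptions}

From now on we assume:
\begin{itemize}
\item[(A1)] $V$ is a non-empty set of infinite places;
\item[(A2)] $S$ contains the primes above $2$;
\item[(A3)] the sign map $K(S,2)\ra\prod_{v\in V\text{ real}}\{\pm1\}$ is surjective.
\end{itemize}
If $R$ contains a complex place, then by (A2) every $L_S(s,\chi)$ vanishes to order greater than $r$, and $\epsilon_T=0$. We therefore suppose that $V$ contains all complex places. We take $v_0$ to be finite. For $1\leq j\leq r$, we fix an embedding $\iota_j:\Qb\ra\C$ inducing $w_j$, and write $|u|_j=|\iota_j(u)|^{[K_{v_j}:\R]}$.

Let $r'$ be the number of real places in $V$. Let $\XX$ be the group of characters $\chi_a$ with $a\in K(S,2)$ positive at these places. It contains the character group of $G$, and by (A3),
\begin{equation} \label{order of X}
|\XX|=2^{r+n+d-r'} .
\end{equation}

\section{The Rubin--Stark element} \label{element}

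\subsection{Explicit description}

For $\chi=\chi_a$ with $a\in K(S,2)$, let $F_\chi=K[x]/(x^2-a)$. Let $E_\chi$ be the group of $S$-units of norm $1$ in $F_\chi$, embedded in $\Qb\st$ by $x\mapsto\sqrt a$. Let $C_\chi$ be the cokernel of $\Cl_S(K)\ra\Cl_S(F_\chi)$. Thus $E_1=\oh_{K,S}\st$ and $C_1=\Cl_S(K)$.

Call $\chi\in\XX$ \emph{minimal} if $L_S(s,\chi)$ vanishes to order exactly $r$ at $s=0$. This means either that $\chi\neq1$ and no place of $R$ splits in $F_\chi$, or that $\chi=1$ and $n=1$. In that case $E_\chi$ has rank $r$. Let $m_\chi$ be the order of its torsion subgroup, and choose a basis $u_1,\dots,u_r$ modulo torsion such that $\Reg_\chi=\det(\log|u_k|_j)$ is positive.

\begin{definition} \label{def I}
Let $\varphi_1,\dots,\varphi_r$ be homomorphisms from a subgroup of finite index in $E_\chi$ to $\Q$ or $\Q_2$, extended linearly to $E_\chi$. If $\chi$ is minimal, put
\[ I_\chi(\varphi_1,\dots,\varphi_r)=\pm\frac{|C_\chi|}{m_\chi}\det(\varphi_j(u_k)), \]
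with the minus sign exactly when $\chi=1$. Otherwise put $I_\chi=0$.
\end{definition}

\begin{lemma} \label{explicit}
For each character $\chi$ of $G$,
\[ \chi(\Theta_T(\varphi_1,\dots,\varphi_r))=(-1)^r\,2^{n-1}\delta_T(\chi)\,I_\chi(\varphi_1,\dots,\varphi_r). \]
\end{lemma}

\begin{proof}
Both sides vanish unless $\chi$ is minimal. For minimal $\chi$, we claim that the leading term of $L_S(s,\chi)$ at $0$ is
\begin{equation} \label{leading term}
L_S^*(0,\chi)=\pm2^{n-1}|C_\chi|\,\Reg_\chi/m_\chi ,
\end{equation}
with the sign of Definition \ref{def I}. For $\chi=1$ this is the class number formula.

Otherwise write $F=F_\chi$, $U=\oh_{K,S}\st$ and $U_F=\oh_{F,S}\st$. Let $h$, $\mathcal{R}$ and $w$ denote $S$-class numbers, $S$-regulators and numbers of roots of unity. Compute regulators in $F$ by omitting the place above $v_0$. At the two places above each $v_j$, replace the two coordinates by their sum and one of them. The matrix for $UE_\chi$ becomes block triangular, with determinant $2^{|S|-1}\mathcal{R}_K\Reg_\chi$ up to sign. Also $[U_F:UE_\chi]=[\Nm\,U_F:U^2]$, and the torsion subgroup of $UE_\chi$ has order $w_Km_\chi/2$. Since $[U:U^2]=2^{|S|}$, we obtain
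\[ L_S^*(0,\chi)=\frac{h_F\mathcal{R}_Fw_K}{h_K\mathcal{R}_Kw_F}=\frac{h_F}{h_K}\,[U:\Nm\,U_F]\,\frac{\Reg_\chi}{m_\chi}. \]
The Herbrand quotient of $U_F$ is $2^{n-1}$. The group $H^1(\Gal(F/K),U_F)$ is the kernel of $\Cl_S(K)\ra\Cl_S(F)$, because $S$ contains the ramified places. Hence $[U:\Nm\,U_F]\,h_F/h_K=2^{n-1}|C_\chi|$, which proves (\ref{leading term}).

Finally, for $u\in E_\chi$ we have $\varphi^G(u)=|G|\varphi(u)e_\chi$, while the Dirichlet map sends $u$ to $-|G|\sum_j\log|u|_j\,e_\chi(w_j-w_0)$. So the left side of the stated formula is $(-1)^r\delta_T(\chi)L_S^*(0,\chi)\det(\varphi_j(u_k))/\Reg_\chi$.
\end{proof}

\subsection{Reduction to one prime in $T$}

The primes in $T$ are odd, by (A2). Lemma \ref{explicit} shows that $\epsilon_T$ is rational. Thus $\Theta_T$ makes sense for $\Z_2$-valued $\varphi_j$, and for any non-empty $T$ disjoint from $S$.

\begin{lemma} \label{one prime}
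Suppose that, for every prime $\q\notin S$, we have $\Theta_{\{\q\}}(\varphi_1,\dots,\varphi_r)\in\Z_2[G]$ for all $\varphi_j\in\Hom(\oh_{L,S,\{\q\}}\st,\Z_2)$. Then the Rubin--Stark Conjecture holds for every $T$ as in Section \ref{conjecture}.
\end{lemma}

\begin{proof}
The group $E_\chi\cap\oh_{L,S,T}\st$ is torsion-free. Its index in $E_\chi$ divides $\delta_T(\chi)$, since $|\delta_T(\chi)|$ is the order of the group of elements of norm $1$ in the residue ring of $F_\chi$ at $T$. So $\delta_T(\chi)I_\chi$ is an integer when the $\varphi_j$ are $\Z$-valued, and $\Theta_T\in|G|^{-1}\Z[G]$. Only integrality at $2$ is therefore in question.

Put $H_T=\Hom(\oh_{L,S,T}\st,\Z_2)$, and let $T'=T\cup\{\q\}$ with $T$ non-empty. Then $\epsilon_{T'}=\delta\epsilon_T$, where $\delta=1-\Nm\q\cdot\mathrm{Frob}_\q$. The $2$-part of $\oh_{L,S,T}\st/\oh_{L,S,T'}\st$ embeds in $\Z_2[G]/(\delta)$. Its Pontryagin dual $H_{T'}/H_T$ is thus a quotient of $\delta^{-1}\Z_2[G]/\Z_2[G]$. Hence $H_{T'}=H_T+\Z_2[G]\varphi_0$ for some $\varphi_0$ with $\delta\varphi_0\in H_T$. As $\Theta_T$ is alternating and $\Z_2[G]$-multilinear, integrality for $T$ implies integrality for $T'$.
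\end{proof}

\subsection{The homomorphisms $\varphi_g$} \label{kummer}

Fix a prime $\q\notin S$, a place $\qq$ of $\Qb$ above it, and an identification $\Z_2(1)=\Z_2$. Let $\UU$ be the group of $u\in\Qb\st$ that are congruent to $1$ modulo every place above $\q$. Each $u\in\UU$ has a unique compatible system $\tilde u$ of $2$-power roots, all congruent to $1$ modulo $\qq$.

\begin{definition}
For $g\in G_K$, let $\varphi_g:\UU\ra\Z_2(1)$ be the homomorphism
\[ \varphi_g(u)=g\bigl(\widetilde{g^{-1}u}\bigr)\big/\tilde u . \]
\end{definition}

Choose a Frobenius element $g_0$ in the decomposition group of $\qq$. Then
\begin{equation} \label{g0}
\varphi_{g_0}=0,\qquad 1-\chi(g_0)\kappa(g_0)=\delta_{\{\q\}}(\chi).
\end{equation}

\begin{lemma} \label{span}
The $\varphi_g$, for $g\in G_K$, span $\Hom(\oh_{L,S,\{\q\}}\st,\Z_2)$ over $\Z_2$.
\end{lemma}

\begin{proof}
By Nakayama's Lemma, it suffices to show that an element $u$ with every $\varphi_g(u)$ even is a square in $\oh_{L,S,\{\q\}}\st$. Let $y$ be the square root of $u$ congruent to $1$ modulo $\qq$. Taking $g\in G_L$ shows that $y\in L$. Taking $g$ arbitrary shows that $y\equiv1$ modulo $g\qq$. So $y\in\oh_{L,S,\{\q\}}\st$.
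\end{proof}

\section{The group $\Gamma$ and the manifold $N$} \label{manifold}

\subsection{The group}

Let $B$ be the quaternion algebra over $K$ ramified exactly at $R$ if $n$ is even, and exactly at $R\smallsetminus\{v_0\}$ if $n$ is odd. It is a division algebra unless $n=1$. Fix a maximal order $\mathcal{M}$, equal to $M_2(\oh_K)$ if $n=1$, and an isomorphism $B\otimes_K\Qb\simeq M_2(\Qb)$. Define
\[ \Gamma=\bigl\{\pm b/\sqrt{\Nrd\,b}\ :\ b\in B\st\text{ normalizes }\mathcal{M}_v\text{ for all }v\notin S\bigr\}\subseteq\SL_2(\Qb). \]
Then $\Gamma/\{\pm1\}$ is an $S$-arithmetic subgroup of $B\st/K\st$, and the reduced norms of the elements $b$ lie in $K(S,2)$.

Let $\rho$ be the standard representation of $\Gamma$. For $g\in G_K$, let $\psi_g:\Gamma\ra\{\pm1\}$ send $\pm b/\sqrt{\Nrd\,b}$ to $\chi_{\Nrd\,b}(g)$. The action of $g$ on matrix entries and its action on the second factor of $B\otimes_K\Qb$ differ by an inner automorphism. Hence
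\begin{equation} \label{galois twist}
g\rho\simeq\psi_g\otimes\rho .
\end{equation}

\subsection{The manifold}

Through $\iota_j$, the group $\Gamma$ acts on hyperbolic space $\HH^3$ and on its spin structure. If $v_j$ is complex, put $X_j=\HH^3$.

If $v_j$ is real, $\Gamma$ preserves a plane $\HH^2\subseteq\HH^3$ and acts on its normal bundle through the sign of $\Nrd\,b$ at $v_j$. Put $X_j=\HH^2\times\mathbb{P}^1(\R)$, where $\Gamma$ acts on the circle through the same sign, with $-1$ acting as $x\mapsto-x$. The tangent bundle of $X_j$ is equivariantly the pull-back of $T\HH^3|_{\HH^2}$, so $X_j$ has an equivariant spin structure. Let $\lambda_j$ be the complexified tautological line bundle on the circle, with the reflection acting as $-1$ on the fibre at $0$ and as $+1$ on the fibre at $\infty$.

Set
\[ X=\prod_{j=1}^rX_j,\qquad \xi=\prod_{v_j\text{ real}}(1-\lambda_j). \]
We now define a spin manifold $N$ of dimension $3r$, with a proper cocompact action of $\Gamma$ and an equivariant map $\pi:N\ra X$. For the reduction theory used, see \cite{borel}.

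If $n$ is even, take $N=X$. If $n$ is odd, $\Gamma$ acts on the Bruhat--Tits tree at $v_0$, whose vertices and unoriented edges we call \emph{cells}. For odd $n\geq3$, let $N$ be the disjoint union of one copy of $X$ for each cell. The copies indexed by edges are given the opposite orientation.

For $n=1$ these copies have cusps, which we remove and glue. A point $x\in X$ and a vertex $y$ determine, up to scaling, a norm on $K_v^2$ for every place $v$; for $v\notin S$ it is the norm attached to $\oh_v^2$. Scale these so that the induced norm on $\bigwedge^2K_v^2$ is the standard one. For a point $c\in\mathbb{P}^1(K)$ spanned by $e\in K^2$, put
\[ H(x,y,c)=\prod_v\|e\|_v^{-1}. \]
This function is $\Gamma$-invariant, and it increases when $y$ moves towards the end $c$ of the tree. If $y$ is an edge, define $H(x,y,c)$ to be the smaller of the values at its two endpoints. Hadamard's inequality and the product formula give
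\begin{equation} \label{disjoint}
H(x,y,c)\,H(x,y,c')\leq1\qquad(c\neq c').
\end{equation}

Let $N_y\subseteq X$ be defined by $H(x,y,c)\leq2$ for all $c$. By Mahler's criterion, $N_y$ is compact modulo the stabilizer of $y$. By (\ref{disjoint}), its boundary is a disjoint union of hypersurfaces indexed by $c$. If $y$ is a vertex and $y'$ is the edge leaving $y$ in the direction of $c$, then the hypersurfaces for $(y,c)$ and $(y',c)$ coincide. This rule pairs off all the boundary components. We glue accordingly, again with the edge pieces oppositely oriented, and call the result $N$. The map $\pi$ has folds along the gluing locus, and $TN\oplus\R\simeq\pi^*TX\oplus\R$ equivariantly. This gives $N$ its spin structure.

\subsection{Elements of order $4$} \label{order 4}

Fix a representative $a$ of each class in $K(S,2)$, and a square root of it. An element of $\Gamma$ has order $4$ exactly when it has trace $0$. It is then uniquely of the form
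\[ \gamma=ib/\sqrt a,\qquad b\in B\smallsetminus K,\quad b^2=a, \]
with $b$ normalizing $\mathcal{M}_v$ for $v\notin S$. We say that $\gamma$ has \emph{type} $\chi=\chi_a$. Note that
\begin{equation} \label{psi value}
\psi_g(\gamma)=\chi_{-1}(g)\chi(g).
\end{equation}

Let $Z_\gamma$ be the centralizer of $\gamma$ in $\Gamma$. Let $\ell:Z_\gamma\ra\Qb\st$ be the character by which it acts on the $i$-eigenline of $\gamma$. Identify $K[b]$ with $F_\chi$. Then $\ell^2$ sends $z/\sqrt{\Nm\,z}$ to $z/\bar z$. For $v\notin S$, the element $z$ normalizes $\mathcal{M}_v$ exactly when $z/\bar z$ is a unit at $v$. So Hilbert's Theorem 90 gives
\begin{equation} \label{centralizer}
\ell^2:Z_\gamma/\{\pm1\}\stackrel{\simeq}{\longrightarrow}E_\chi .
\end{equation}

Let $\mathcal{C}$ be the quotient, by squares, of the $S$-ray class group of $K$ modulo the real places in $R$. Its order is a multiple of $2^d$.

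\begin{lemma} \label{count}
If $\chi$ is minimal, then the elements of type $\chi$ form $|C_\chi|/|\mathcal{C}|$ conjugacy classes in $\Gamma$.
\end{lemma}

\begin{proof}
The algebra $F_\chi$ embeds in $B$, so we may choose a non-central $b_0\in B$ with $b_0^2=a$. All other choices are conjugate to $b_0$ under $B\st$.

Let $\mathcal{V}$ be the restricted product, over $v\notin S$, of the sets of maximal orders in $B_v$, with base point $\mathcal{M}$. By strong approximation and the norm theorem \cite[Ch.~III]{vigneras}, the reduced norm identifies $B\st\backslash\mathcal{V}$ with $\mathcal{C}$. The conjugacy classes to be counted correspond to the $F_\chi\st$-orbits of those points of $\mathcal{V}$ that are fixed by $b_0$ and have trivial class in $\mathcal{C}$.

Let $v\notin S$. Then $v$ is odd and $a$ has even valuation at $v$. So the orders fixed by $b_0$ are those containing the maximal order of $F_\chi\otimes K_v$, and $(F_\chi\otimes K_v)\st$ permutes them transitively. It follows that the $F_\chi\st$-orbits of fixed points in $\mathcal{V}$ form a torsor under $C_\chi$. The map from this torsor to $\mathcal{C}$ is equivariant for the norm $C_\chi\ra\mathcal{C}$.

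This norm is surjective. That is clear for $\chi=1$. For $\chi\neq1$, it holds because $v_0$ splits in the class field of $\mathcal{C}$ but not in $F_\chi$.
\end{proof}

\subsection{Fixed points} \label{fixed points}

Let $\gamma$ have type $\chi_a$. If $v_j$ is complex, the fixed set of $\gamma$ in $X_j$ is a geodesic. If $v_j$ is real, it is the product of a geodesic and $\{0,\infty\}$ when $a>0$ at $v_j$, and the product of a point and the circle when $a<0$. In all cases $N^\gamma$ has dimension $r$.

Suppose that $\chi=\chi_a\in\XX$. Let $X_0^\gamma$ be the component of $X^\gamma$ on which all circle coordinates are $0$. We identify it with $\R^r$ in such a way that $z\in Z_\gamma$ acts as translation by $(\log|\ell(z)^2|_j)_j$. This orients $X_0^\gamma$. Let $N_0^\gamma$ be the part of $N^\gamma$ lying over $X_0^\gamma$, with this orientation on the vertex pieces and the opposite one on the edge pieces.

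For a torsion-free subgroup $A$ of finite index in $Z_\gamma$ and a class $\alpha\in H^r(A,\Q_2)=\bigwedge^r\Hom(A,\Q_2)$, put
\[ \int_\gamma\alpha=\frac1{[Z_\gamma:A]}\int_{A\backslash N_0^\gamma}\alpha . \]
This is unchanged when $A$ is made smaller.

\begin{prop} \label{integrals}
There is $\sigma_0\in G_K$ such that, for all $\chi\in\XX$ and all $\varphi_1,\dots,\varphi_r$,
\[ \sum_\gamma\int_\gamma(\varphi_1\circ\ell^2)\wedge\dots\wedge(\varphi_r\circ\ell^2)=\frac{\chi(\sigma_0)}{2|\mathcal{C}|}\,I_\chi(\varphi_1,\dots,\varphi_r), \]
where $\gamma$ runs through the conjugacy classes of type $\chi$.
\end{prop}

\begin{proof}
If $n$ is even, take $\sigma_0=1$. If $n$ is odd, choose $\sigma_0$ so that $\chi_a(\sigma_0)=(-1)^{\ord_{v_0}(a)}$ for all $a\in K(S,2)$.

We begin with an observation for $n=1$. If $\gamma$ fixes $x$ and $y$, and $H(x,y,c)\geq2$, then $\gamma$ fixes $c$, by (\ref{disjoint}). This is impossible when $\chi\neq1$. So for $\chi\neq1$ and any odd $n$, the manifold $N_0^\gamma$ consists of one copy of $X_0^\gamma$ for each cell fixed by $\gamma$.

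Suppose that $\chi$ is not minimal but that some $\gamma$ has type $\chi$. No place at which $B$ ramifies can split in $F_\chi$. So $n$ is odd, $\chi\neq1$, and $v_0$ splits in $F_\chi$. The fixed cells then form a tree lying within a bounded distance of a line. We may take $A=A_1\times\Z$, where $A_1$ acts trivially on this tree and $\Z$ acts freely. The quotient graph has equally many vertices and edges. Each of them contributes a copy of $A_1\backslash X_0^\gamma$, and the contributions cancel.

Now let $\chi$ be minimal. Then $A\backslash X_0^\gamma$ is a torus of dimension $r$. By (\ref{centralizer}), the term for $\gamma$ is
\[ \deg(N_0^\gamma\ra X_0^\gamma)\cdot\frac{\det(\varphi_j(u_k))}{2m_\chi}. \]
By Lemma \ref{count}, it remains to show that the degree is $\chi(\sigma_0)$ for $\chi\neq1$ and $-1$ for $\chi=1$. This is clear if $n$ is even.

If $n$ is odd and $\chi\neq1$, the degree is the number of fixed vertices minus the number of fixed edges. When $\ord_{v_0}(a)$ is even, the fixed cells form a finite tree, and the degree is $1$. When it is odd, $\gamma$ inverts one edge and fixes no other cell, and the degree is $-1$.

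Finally, let $\chi=1$, so that $n=1$. The fixed cells form a tree within a bounded distance of the line joining the two points $c_\pm\in\mathbb{P}^1(K)$ fixed by $\gamma$. The preimages of a general point $x\in X_0^\gamma$ correspond to the fixed cells $y$ with $H(x,y,c_\pm)<2$. The excluded cells form two disjoint subtrees, one containing each end. Collapsing each of these to a vertex leaves a finite tree. So, among the remaining cells, the number of vertices minus the number of edges is $1-2=-1$.
\end{proof}

\begin{remark}
The sign found in the last paragraph matches the sign of the leading term of the Dedekind zeta function in (\ref{leading term}). This agreement is needed, since the congruence to be proved is modulo a multiple of $4$ as soon as $K$ has a complex place.
\end{remark}

\section{The class $\omega$} \label{class}

\subsection{$K$-theory with a Galois action}

Let $\KK$ be the $K(1)$-localization, at the prime $2$, of the algebraic $K$-theory spectrum of $\Qb$. It is a commutative ring spectrum on which $G_K$ acts. By Suslin's theorems \cite{suslin1,suslin2}, the embedding $\iota_1$ and the map from algebraic to topological $K$-theory identify $\KK$ with $2$-completed periodic complex $K$-theory.

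For a space $Y$, write $\KK(Y)$ for the function spectrum, so that $\KK^{-k}(Y)=\pi_k\KK(Y)$. We suppress powers of the Bott element.

A representation $\tau$ of a discrete group $\Delta$ over $\Qb$ gives a map $[\tau]:B\Delta\ra\Omega^\infty\KK$. This construction is compatible with sums and tensor products, an isomorphism of representations gives a homotopy, and $g_*[\tau]=[g\tau]$. Under Suslin's identification, $[\tau]$ is the class of the flat bundle attached to $\iota_1\tau$.

The group $\varprojlim\Qb\st$, formed with respect to squaring, is uniquely $2$-divisible. It is an extension of $\Qb\st$ by $\Z_2(1)$. Hence the $2$-completion of $B\Qb\st$ is $K(\Z_2(1),2)$, and the class of a character factors, Galois-equivariantly, through this space. We shall use two consequences for a free abelian group $A$ of finite rank.
\begin{itemize}
\item[(a)] A lift of a character $A\ra\Qb\st$ to $\varprojlim\Qb\st$ gives a null-homotopy of the map $BA\ra K(\Z_2(1),2)$.
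\item[(b)] Two lifts differ by some $c\in\Hom(A,\Z_2(1))$. The resulting loop has class $\pm c$ in $\KK^{-1}(BA)$, where $\KK^*(BA)=\bigwedge^*\Hom(A,\Z_2)$ and the sign is a matter of convention.
\end{itemize}

Let $P$ be the $2$-completed classifying space of the Lie group $\SL_2(\C)$, and let $t\in\KK^0(P)$ be the class of the standard representation. Then $\KK^0(P)=\Z_2[[t-2]]$ and $\KK^{-1}(P)=0$. The representation $\iota_1\rho$ gives a map $f:B\Gamma\ra P$ with $f^*t=[\rho]$. We write $t$ for this class too.

\begin{lemma} \label{adams}
For $g\in G_K$, we have $g_*t=p_gt$ for some $p_g\in\KK^0(P)$ whose value at $t=0$ is $\chi_{-1}(g)\kappa(g)$.
\end{lemma}

\begin{proof}
Restriction to the diagonal subgroup $\mu_{2^\infty}$ identifies $\KK^0(P)$ with the invariants of $\Z_2[[x-1]]$ under $x\mapsto x^{-1}$. Here $x$ is the tautological character, and $t=x+x^{-1}$. With $\kappa=\kappa(g)$, we have $g_*t=x^\kappa+x^{-\kappa}$. This series vanishes at $x=\pm i$, so it is divisible by $t$, by Weierstrass division. The quotient is invariant, and its value at $x=i$ is $\kappa(i^\kappa-i^{-\kappa})/(i-i^{-1})$.
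\end{proof}

\subsection{Definition of $\omega$}

For a $\KK(P)$-module $M$, let $M/t$ be the cofibre of multiplication by $t$, and let $\partial:\pi_k(M/t)\ra\pi_{k-1}M$ be the boundary map.

The ring $\pi_*\KK(P)$ is concentrated in even degrees, and $t$ is not a zero-divisor in it. By \cite[Proposition 3.1]{strickland}, $\KK(P)/t$ therefore has an associative product with two-sided unit in the homotopy category of $\KK(P)$-modules. Fix one. Then for each commutative $\KK(P)$-algebra $M$, the graded group $\pi_*(M/t)$ is an algebra over $\pi_*M$, naturally in $M$. It need not be commutative.

For $g\in G_K$, we have two homotopies on $B\Gamma$:
\begin{equation} \label{two homotopies}
g_*t\simeq\psi_g\,t,\qquad g_*t\simeq p_g\,t .
\end{equation}
The first comes from (\ref{galois twist}). The second is pulled back from $P$, by Lemma \ref{adams}. Together they give a null-homotopy of $(\psi_g-p_g)t$, that is, an element
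\[ \eta_g\in\pi_1(\KK(B\Gamma)/t),\qquad \partial\eta_g=\psi_g-p_g . \]

\begin{definition}
Let $g_0$ be as in (\ref{g0}), and let $g_1,\dots,g_r\in G_K$. Put
\[ \omega=\partial(\eta_{g_0}\eta_{g_1}\cdots\eta_{g_r})\in\KK^{-r}(B\Gamma). \]
\end{definition}

Since $\omega$ lies in the image of $\partial$, we have
\begin{equation} \label{killed by t}
t\,\omega=0 .
\end{equation}

\subsection{Restriction to centralizers}

Let $\gamma$ have order $4$ and type $\chi$, and put $C=\langle\gamma\rangle$. Choose a free abelian subgroup $A$ of finite index in $Z_\gamma$, consisting of squares, with $\ell(A)\subseteq\UU$. Then $\ell(A)\subseteq E_\chi$, and every $\psi_g$ is trivial on $A$. Let $\vartheta$ be the character of $C\times A$ that is trivial on $A$ and sends $\gamma$ to $i$. We have
\[ \KK^*(B(C\times A))=\Z_2[\vartheta]/(\vartheta^4-1)\otimes\textstyle\bigwedge^*\Hom(A,\Z_2). \]
Restricting to $C\times A$ and putting $\vartheta=i$ defines the Chern character at $\gamma$,
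\[ \ch_\gamma:\KK^*(B\Gamma)\ra H^*(A,\Q_2(i)). \]

\begin{prop} \label{character of omega}
The component of degree $r$ of $\ch_\gamma(\omega)$ is
\[ \pm\,i^r\,\chi(g_0g_1\cdots g_r)\,\delta_{\{\q\}}(\chi)\;(\varphi_{g_1}\circ\ell^2)\wedge\dots\wedge(\varphi_{g_r}\circ\ell^2), \]
with a sign independent of $\gamma$ and $\chi$.
\end{prop}

\begin{proof}
On $C\times A$ we have $\rho=\ell\oplus\ell^{-1}$. So $f$ restricts to a composite
\[ B(C\times A)\ra K(\Z_2(1),2)\ra P . \]
The resulting identification of $t$ with $[\ell]+[\ell^{-1}]$ is unambiguous, because $\KK^{-1}(B\Qb\st)=0$.

The roots chosen in Section \ref{kummer} give a lift $\tilde\ell$ of $\ell|_A$. By (a), this lift deforms $\ell$ to $\vartheta$, and hence deforms $f$ to a map that factors through $BC$. We use this deformation to identify $\KK(B(C\times A))$ with $\KK(BC)\wedge_\KK\KK(BA)$, where $\KK(P)$ acts through the first factor.

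We follow the two homotopies (\ref{two homotopies}) through the deformation. The second is pulled back from $P$, so it becomes a homotopy pulled back from $BC$. The first is the sum of the two homotopies given by the equalities of characters
\[ g\ell^{\pm1}=\psi_g\,\ell^{\pm\chi(g)} . \]
These equalities hold on $A$ because $\ell(A)\subseteq E_\chi$, and at $\gamma$ by (\ref{psi value}). The scalars by which (\ref{galois twist}) acts on the two eigenlines have no effect, since $\pi_1\KK=0$.

The left side of each equality is deformed by the lift $g\tilde\ell^{\pm1}$, and the right side by the lift $\tilde\ell^{\pm\chi(g)}$. These two lifts differ by $\pm c_g$, where
\[ c_g=g\tilde\ell\big/\tilde\ell^{\chi(g)}=\chi(g)\,\varphi_g\circ\ell\ \in\Hom(A,\Z_2(1)), \]
the last expression being written additively. By (b) and multiplicativity, the first homotopy therefore differs from the corresponding homotopy for $C$ by the loop
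\[ h_g=\pm(\vartheta^{\kappa(g)}-\vartheta^{-\kappa(g)})\,c_g\in\KK^{-1}(B(C\times A)), \]
with a universal sign. In other words, the restriction of $\eta_g$ is the sum of the image of $h_g$ and an element $\eta_g^C$ coming from $\pi_1(\KK(BC)/t)$. The latter satisfies $\partial\eta_g^C=\psi_g-p_g$.

Let $\KK_\gamma$ be obtained from $\KK(BC)$ by inverting $2$ and $1-\vartheta^2$. Its homotopy groups are $\Q_2(i)$ in even degrees and $0$ in odd degrees, and $t$ maps to $0$. Hence $\pi_*(\KK_\gamma/t)$ is free over $\pi_*\KK_\gamma$ on $1$ and the unique element $\nu$ of degree $1$ with $\partial\nu=1$. For reasons of parity, $\nu^2$ is a scalar.

We compute in the graded tensor product
\[ \pi_*\bigl((\KK_\gamma\wedge_\KK\KK(BA))/t\bigr)=\pi_*(\KK_\gamma/t)\otimes\textstyle\bigwedge^*\Hom(A,\Z_2). \]
By (\ref{psi value}), Lemma \ref{adams} and the identity $2\,\varphi_g\circ\ell=\varphi_g\circ\ell^2$, the image of $\eta_g$ is
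\[ \chi_{-1}(g)\chi(g)\Bigl((1-\chi(g)\kappa(g))\,\nu\ \pm\ i\,\varphi_g\circ\ell^2\Bigr). \]
By (\ref{g0}), the second summand vanishes for $g=g_0$. Now $\ch_\gamma(\omega)$ is the coefficient of $\nu$ in the product of these images for $g_0,\dots,g_r$. Its component of exterior degree $r$ is obtained by taking the first summand for $g_0$ and the second summand for each of $g_1,\dots,g_r$. This gives the stated formula.
\end{proof}

\section{The congruence} \label{congruence}

\subsection{The fixed point formula}

\begin{lemma} \label{index}
Let $y\in\KK^{-r}(B\Gamma)$ satisfy $ty=0$. Then
\[ 2^{r'-r}\sum_\gamma\int_\gamma\ch_\gamma(y)\in\Z_2[i], \]
where $\gamma$ runs through the conjugacy classes of elements of order $4$ with type in $\XX$, and only the component of degree $r$ is integrated.
\end{lemma}

\begin{proof}
Choose a torsion-free normal subgroup $\Gamma_1$ of finite index in $\Gamma$. The finite group $Q=\Gamma/\Gamma_1$ acts on the closed spin manifold $M=\Gamma_1\backslash N$ and on its spin structure. Pull $y$ back to $EQ\times_QM$.

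By the Atiyah--Segal completion theorem \cite{aseg}, $\KK^*(EQ\times_QM)$ is the completion of $K_Q^*(M)$ at the ideal generated by $2$ and the augmentation ideal of the representation ring $R(Q)$. This completion is the direct factor of $K_Q^*(M)\otimes\Z_2$ cut out by the characteristic function of the elements of $2$-power order, which is an idempotent in $R(Q)\otimes\Z_2$. We may thus regard $y\,\pi^*\xi$ as an element of $K_Q^{-r}(M)\otimes\Z_2$.

As $\dim M=3r$, the Dirac operator twisted by this element has an index in $R(Q)\otimes\Z_2$. (For odd $r$, one forms the index on $M\times S^1$.) The multiplicity of the trivial representation in the index lies in $\Z_2$.

We compute this multiplicity by averaging the equivariant index formula \cite{ab,asing} over $Q$. Collecting the components of the fixed sets according to conjugacy classes in $\Gamma$, we obtain
\begin{equation} \label{lefschetz}
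\sum_\gamma\int_{Z_\gamma\backslash N^\gamma}\ch_\gamma(y)\,\ch_\gamma(\pi^*\xi)\,\hat A_\gamma(N)\ \in\Z_2 .
\end{equation}
Here $\gamma$ runs through the classes of elements of $2$-power order, and $\hat A_\gamma$ is the local term for the Dirac operator. Each integral is an orbifold integral: one integrates over the quotient by a torsion-free subgroup of finite index in the centralizer $Z_\gamma$, and divides by the index.

If $\gamma$ does not have order $4$, the trace of $\rho(\gamma)$ is non-zero. Then $\ch_\gamma(t)$ is invertible, and $ty=0$ forces $\ch_\gamma(y)=0$.

Let $\gamma$ have order $4$. The bundles $\lambda_j$ are flat, so $\ch_\gamma(1-\lambda_j)$ is $2$ where $\gamma$ acts on the fibre of $\lambda_j$ as $-1$, and $0$ elsewhere. Hence $\ch_\gamma(\pi^*\xi)$ vanishes unless the type of $\gamma$ lies in $\XX$. In that case it equals $2^{r'}$ on $N_0^\gamma$ and $0$ on the rest of $N^\gamma$.

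On $A\backslash N_0^\gamma$, with $A$ small enough, the tangent bundle is stably trivial. The normal bundle is a sum of $r$ flat oriented plane bundles, each rotated by $\gamma$ through the angle $\pi$. All rational characteristic classes of positive degree therefore vanish. So $\hat A_\gamma(N)$ is a constant, equal to $(2\sin(\pi/2))^{-r}=2^{-r}$ times a fourth root of unity.

With the orientations of Section \ref{fixed points}, this root of unity does not depend on $\gamma$. Indeed, any two elements of order $4$ in $\SL_2(\C)$ are conjugate. A conjugating element respects the spin structure of $\HH^3$ and the $\iota_j(i)$-eigenlines, and hence the orientations of the two axes. On an edge piece, the orientations of $N$ and of $N_0^\gamma$ have both been reversed. The lemma now follows from (\ref{lefschetz}).
\end{proof}

\subsection{The main theorem}

\begin{prop} \label{key congruence}
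For all $\sigma,g_1,\dots,g_r\in G_K$,
\[ \sum_{\chi\in\XX}\chi(\sigma)\,\delta_{\{\q\}}(\chi)\,I_\chi(\varphi_{g_1},\dots,\varphi_{g_r})\ \in\ 2^{r-r'+d+1}\,\Z_2 . \]
\end{prop}

\begin{proof}
Let $\tau\in G_K$. By (\ref{killed by t}), Lemma \ref{index} applies to $y=\psi_\tau\omega$. By (\ref{psi value}), we have $\ch_\gamma(\psi_\tau)=\chi_{-1}(\tau)\chi(\tau)$ for $\gamma$ of type $\chi$. Substituting Propositions \ref{character of omega} and \ref{integrals}, and discarding a fourth root of unity, we find that
\[ \frac{2^{r'-r}}{2|\mathcal{C}|}\sum_{\chi\in\XX}\chi(\tau\sigma_0g_0\cdots g_r)\,\delta_{\{\q\}}(\chi)\,I_\chi(\varphi_{g_1},\dots,\varphi_{g_r}) \]
lies in $\Z_2[i]\cap\Q_2=\Z_2$. The element $\tau$ is arbitrary, and $2^d$ divides $|\mathcal{C}|$.
\end{proof}

\begin{theorem} \label{main}
Let $L/K$ be a multiquadratic extension of number fields, and let $S$, $T$ and $V$ be as in Section \ref{conjecture}. If \textup{(A1)--(A3)} hold, then the Rubin--Stark Conjecture is true for $(L/K,S,T,V)$.

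In particular, it is true whenever $L$ is totally imaginary, $V$ is a non-empty set of complex places, and $S$ contains the primes above $2$.
\end{theorem}

\begin{proof}
By Lemmas \ref{one prime} and \ref{span}, it suffices to show that $\Theta_{\{\q\}}(\varphi_{g_1},\dots,\varphi_{g_r})$ lies in $\Z_2[G]$. For $\chi\in\XX$, put
\[ \Theta_\chi=(-1)^r2^{n-1}\delta_{\{\q\}}(\chi)I_\chi(\varphi_{g_1},\dots,\varphi_{g_r}). \]
By Proposition \ref{key congruence} and (\ref{order of X}),
\[ \frac1{|\XX|}\sum_{\chi\in\XX}\chi(\sigma)\Theta_\chi\in\Z_2\qquad\text{for all }\sigma\in G_K . \]
So the $\Theta_\chi$ are the character values of an element of $\Z_2[G']$, where $G'$ is the quotient of $G_K$ dual to $\XX$. By Lemma \ref{explicit}, the image of this element in $\Z_2[G]$ is $\Theta_{\{\q\}}(\varphi_{g_1},\dots,\varphi_{g_r})$.
\end{proof}

\section{Corollaries} \label{cors}

We first remove the dependence of the hypotheses on $L$ and $V$.

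\begin{cor}
Every number field $K$ has a finite set of places $S_0$ with the following property. The Rubin--Stark Conjecture holds for every multiquadratic extension $L/K$, every $S\supseteq S_0$, every $T$, and every non-empty set $V$ of split infinite places.
\end{cor}

\begin{proof}
Choose finitely many elements of $K\st$ that realize all signatures. Let $S_0$ consist of the infinite places, the primes above $2$, and the primes at which one of these elements is not a unit.
\end{proof}

In rank one, we obtain Stark's abelian conjecture in its original form, including the abelian condition.

\begin{cor}
Suppose that $K$ has exactly one complex place $v$. Let $L/K$ be multiquadratic, and let $S$ contain the infinite places, the ramified places and the primes above $2$, with $|S|\geq3$. Let $w$ be a place of $L$ above $v$, and let $e$ be the number of roots of unity in $L$. Then there is $u\in L\st$, of absolute value $1$ at all places not above $v$, such that $L(u^{1/e})/K$ is abelian and
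\[ L_S'(0,\chi)=-\frac1e\sum_{\sigma\in G}\chi(\sigma)\log|\sigma u|_w \]
for every character $\chi$ of $G$.
\end{cor}

\begin{proof}
By \cite[Proposition 2.5]{rubin}, this statement is equivalent to the Rubin--Stark Conjecture for $V=\{v\}$ and all $T$.
\end{proof}

We now return to Tate sequences. As in \cite{buck:conn}, a place with full decomposition group simplifies the right-hand end of the sequence. In the following situation that end is free at $2$, and Theorem \ref{main} gives the whole of the ETNC.

\begin{cor} \label{etnc}
Let $K$ be a number field with odd narrow class number and exactly one prime $\p_0$ above $2$. Let $L/K$ be a multiquadratic extension unramified at all places other than $\p_0$, the infinite ones included. Then the ETNC for $(h^0(\mathrm{Spec}\,L),\Z[G])$ holds. So do the Lifted Root Number Conjecture and Chinburg's root number conjecture for $L/K$.
\end{cor}

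\begin{proof}
The ETNC implies the other two conjectures \cite{burns:etnc}. At odd primes $p$, the order $\Z_p[G]$ is maximal, and the ETNC follows from Tate's theorem on rational characters \cite[Ch.~II, Theorem 6.8]{tate}. It remains to treat $p=2$.

Let $V$ be the set of all infinite places, and let $S=V\cup\{\p_0\}$. Condition (A3) holds because the units of $K$ take all signatures. Take $T=\{\q\}$, where $\q$ is prime to the number of roots of unity in $L$ and some $S$-unit of $K$ is not a square modulo $\q$. Then the $S$-ray class group $\Cl_{S,T}(K)$ has odd order.

Let $L'$ be the class field of the $2$-part of $\Cl_{S,T}(L)$. It is a Galois $2$-extension of $K$. Suppose that a decomposition group at $\p_0$ were a proper subgroup of $\Gal(L'/K)$. It would then lie in a subgroup of index $2$. This would give a quadratic extension of $K$, split at $S$ and of conductor dividing $\q$, which is impossible. Hence $\p_0$ has full decomposition group in $L'/K$. It follows that $L'=L$, so $\Cl_{S,T}(L)$ has odd order. It also follows that the group $X_{L,S}$ of divisors of degree $0$ above $S$ is $\Z[G]$-free on $w_1-w_0,\dots,w_r-w_0$.

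We use the $T$-modified Tate sequence of \cite[Sections 2--3]{bks}. It is a perfect complex $D$ of $\Z[G]$-modules, acyclic outside degrees $0$ and $1$. We have $H^0(D)=\oh_{L,S,T}\st$, and $H^1(D)$ is an extension of $X_{L,S}$ by $\Cl_{S,T}(L)$. The ETNC asserts that the zeta element, defined by the leading terms and the Dirichlet map, is a basis of the determinant of $D$.

By what we have shown, $H^1(D)\otimes\Z_2$ is free of rank $r$ over the local ring $\Z_2[G]$. Since $D$ is perfect, the same is true of $U=\oh_{L,S,T}\st\otimes\Z_2$. All characters of $G$ are minimal. So the $2$-part of the ETNC says precisely that $\epsilon_T$ is a basis of $\bigwedge^r_{\Z_2[G]}U$.

Let $b_1,\dots,b_r$ be a basis of $U$, and let $\varphi_1^G,\dots,\varphi_r^G$ be the dual basis. Then
\[ \epsilon_T=\Theta_T(\varphi_1,\dots,\varphi_r)\,b_1\wedge\dots\wedge b_r , \]
and the coefficient lies in $\Z_2[G]$ by Theorem \ref{main}. The norms of the $b_k$ form a basis of $U^G=\oh_{K,S,T}\st\otimes\Z_2$ dual to the $\varphi_j$. So by Lemma \ref{explicit}, the augmentation of the coefficient is $|\Cl_{S,T}(K)|$ times a $2$-adic unit. The coefficient is therefore a unit of $\Z_2[G]$.
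\end{proof}

\begin{remark}
The largest extension allowed in Corollary \ref{etnc} has group $(\Z/2\Z)^{r_2+1}$. The hypotheses hold, for example, when $K$ is any finite subextension of the maximal $2$-extension of $\Q(i)$ unramified outside $2$. The Galois group of that extension is a free pro-$2$-group of rank $2$. The corollary thus covers infinitely many base fields that are not abelian over any imaginary quadratic field, with groups $G$ of unbounded rank.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ab} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II. Applications}, Ann. of Math. 88 (1968), 451--491.

\bibitem{aseg} M. F. Atiyah and G. B. Segal, \emph{Equivariant $K$-theory and completion}, J. Differential Geom. 3 (1969), 1--18.

\bibitem{asing} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.

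\bibitem{borel} A. Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. IH\'ES 16 (1963), 5--30.

\bibitem{brown} K. S. Brown, \emph{Euler characteristics of discrete groups and $G$-spaces}, Invent. Math. 27 (1974), 229--264.

\bibitem{buck:conn} P. R. Buckingham, \emph{Connecting homomorphisms associated to Tate sequences}, Acta Arith. 149 (2011).

\bibitem{buck:rubin} P. R. Buckingham, \emph{The equivalence of Rubin's conjecture and the ETNC/LRNC for certain biquadratic extensions}, Glasgow Math. J. 56 (2014), 335--353.

\bibitem{bmc} D. Bullach and D. Macias Castillo, \emph{Annihilating class groups in $p$-elementary abelian extensions}, Math. Proc. Cambridge Philos. Soc. (2025); arXiv:2310.10468.

\bibitem{burns:etnc} D. Burns, \emph{Equivariant Tamagawa numbers and Galois module theory I}, Compositio Math. 129 (2001), 203--237.

\bibitem{burns:cong} D. Burns, \emph{Congruences between derivatives of abelian $L$-functions at $s=0$}, Invent. Math. 169 (2007), 451--499.

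\bibitem{bks} D. Burns, M. Kurihara and T. Sano, \emph{On zeta elements for $\mathbb{G}_m$}, Doc. Math. 21 (2016), 555--626.

\bibitem{chinburg} T. Chinburg, \emph{On the Galois structure of algebraic integers and $S$-units}, Invent. Math. 74 (1983), 321--349.

\bibitem{dk} S. Dasgupta and M. Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. 197 (2023), 289--388.

\bibitem{dst} D. S. Dummit, J. W. Sands and B. Tangedal, \emph{Stark's conjecture in multi-quadratic extensions, revisited}, J. Th\'eor. Nombres Bordeaux 15 (2003), 83--97.

\bibitem{df} W. G. Dwyer and E. M. Friedlander, \emph{Algebraic and \'etale $K$-theory}, Trans. Amer. Math. Soc. 292 (1985), 247--280.

\bibitem{grw} K. W. Gruenberg, J. Ritter and A. Weiss, \emph{A local approach to Chinburg's root number conjecture}, Proc. London Math. Soc. 79 (1999), 47--80.

\bibitem{mc} D. Macias Castillo, \emph{On higher-order Stickelberger-type theorems for multi-quadratic extensions}, Int. J. Number Theory 8 (2012), 95--110.

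\bibitem{rw} J. Ritter and A. Weiss, \emph{A Tate sequence for global units}, Compositio Math. 102 (1996), 147--178.

\bibitem{rubin} K. Rubin, \emph{A Stark conjecture ``over $\Z$'' for abelian $L$-functions with multiple zeros}, Ann. Inst. Fourier 46 (1996), 33--62.

\bibitem{sands} J. W. Sands, \emph{Popescu's conjecture in multi-quadratic extensions}, in: Stark's Conjectures: Recent Work and New Directions, Contemp. Math. 358, Amer. Math. Soc., 2004.

\bibitem{strickland} N. P. Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. 351 (1999), 2569--2606.

\bibitem{suslin1} A. A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. 73 (1983), 241--245.

\bibitem{suslin2} A. A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984), 301--318.

\bibitem{tate} J. Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Progr. Math. 47, Birkh\"auser, 1984.

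\bibitem{vigneras} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\end{thebibliography}

\end{document}
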